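\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Thmint}{Theorem}
\renewcommand{\theThmint}{\Alph{Thmint}}
\newtheorem{Corint}[Thmint]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Cs}{C$^\ast$}
\newcommand{\sd}{^{\ast\ast}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\rg}{\mathrm{C}_{\mathrm r}^\ast}
\newcommand{\rc}{\rtimes_{\mathrm r}}
\newcommand{\vnc}{\mathbin{\bar{\rtimes}}}
\newcommand{\vnt}{\mathbin{\bar{\otimes}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\QN}{QN}

\title[Non-injective representations of crossed products]
{On the non-injective representations of reduced crossed products by hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary~22D25, 46L55, Secondary~46L10, 46B28}
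\keywords{Second duals, injectivity, hyperbolic groups, fixed point algebras, quasi-normalizers}

\begin{document}

\begin{abstract}
We prove that a tempered unitary representation of a hyperbolic group $\Gamma$ generates an injective von Neumann algebra whenever it is disjoint from the regular representation.
More generally, for every action of $\Gamma$ on a unital nuclear \Cs-algebra $B$, the second dual of $B\rc\Gamma$ is the direct sum of $B\sd\vnc\Gamma$ and an injective von Neumann algebra.
In particular, $\mathcal{O}_2$ has an automorphism whose fixed point algebra has exactly one non-injective factor representation.
As applications, we obtain rigidity results for \Cs-algebras without traces, extend the Popa--Vaes dichotomy from normalizers to quasi-normalizers, and show that the dual of $\rg(\mathbb{Z}^2\rtimes\SL(2,\mathbb{Z}))$ has the approximation property but not the bounded approximation property.
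\end{abstract}
\maketitle

\section{Introduction}
By the work of Connes \cite{Con} and Choi--Effros \cite{CE}, a \Cs-algebra is nuclear exactly when all of its representations generate injective von Neumann algebras.
Fixed point algebras of amenable group actions inherit injectivity, but they need not inherit nuclearity \cite{Kir}.
Suzuki \cite{Suz} made this failure concrete.
Given a countable group $\Gamma$ with the approximation property of Haagerup--Kraus \cite{HK}, he constructed outer actions of all countably infinite groups on the Cuntz algebra $\mathcal{O}_2$ with fixed point algebra $\rg(\Gamma)$.
His method also realizes $B\rc\Gamma$ whenever $B$ is unital, separable, nuclear and $\Gamma$-simple.

To measure how far these algebras are from being nuclear, one would like to know \emph{which} of their representations are responsible for the failure.
For non-amenable $\Gamma$, the regular representation of $\rg(\Gamma)$ is one of them.
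Since $\rg(\Gamma)$ is not of type I, one might expect a wild family of others.
Our main result shows that for hyperbolic groups there are no others.

\begin{Thmint}\label{Thm:bidual}
Let $\Gamma$ be a countable weakly amenable bi-exact group, for instance a hyperbolic group.
Let $\Gamma$ act on a unital nuclear \Cs-algebra $B$.
Then the kernel of the canonical normal surjection
\[(B\rc\Gamma)\sd\longrightarrow B\sd\vnc\Gamma\]
is an injective von Neumann algebra.
In particular,
\[\rg(\Gamma)\sd\cong L(\Gamma)\oplus R\qquad\text{with $R$ injective.}\]
\end{Thmint}

Hyperbolic groups are weakly amenable by \cite{Oz08} and bi-exact by Chapter 15 of \cite{BO}.
Neither assumption can be dropped (Remark \ref{Rem:sharp}).
As far as we know, Theorem \ref{Thm:bidual} is new already for $\rg(\mathbb{F}_2)$.
It implies that, for an infinite ICC hyperbolic group $\Gamma$, the fixed point algebra $\rg(\Gamma)\subset\mathcal{O}_2$ from \cite{Suz} has just one non-injective factor representation up to quasi-equivalence.
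All of its representations of type II$_\infty$ or III generate injective algebras.

We derive Theorem \ref{Thm:bidual} from a statement with arbitrary coefficients.

\begin{Thmint}\label{Thm:general}
Let a countable weakly amenable bi-exact group $\Gamma$ act on a unital \Cs-algebra $B$.
Let $\pi$ be a representation of $B\rc\Gamma$ which is disjoint from the regular representation induced by $\pi|_B$.
Then there is a $\Gamma$-equivariant unital completely positive map
\[\ell^\infty(\Gamma)\longrightarrow \pi(B)'\cap\pi(B\rc\Gamma)''.\]
\end{Thmint}

Here $\Gamma$ acts on $\ell^\infty(\Gamma)$ by left translation and on the target by conjugation.

Rigidity of von Neumann algebras is usually transferred to \Cs-algebras by means of a trace.
Theorem \ref{Thm:bidual} singles out the relevant representations without one.
The next corollary therefore applies to purely infinite algebras such as $\rg(\Gamma)\otimes\mathcal{O}_2$.

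\begin{Corint}\label{Cor}
Let $\Gamma_1$ and $\Gamma_2$ be non-elementary hyperbolic groups.
\begin{enumerate}
\item Suppose that both groups are ICC and that $\rg(\Gamma_1)\otimes D_1\cong\rg(\Gamma_2)\otimes D_2$ for some non-zero unital separable nuclear \Cs-algebras $D_1,D_2$.
Then $L(\Gamma_1)$ and $L(\Gamma_2)$ are stably isomorphic.
\item Let $\Gamma_i\curvearrowright X_i$ be free actions on compact metrizable spaces.
Every isomorphism $C(X_1)\rc\Gamma_1\cong C(X_2)\rc\Gamma_2$ induces a bijection between the non-amenable ergodic quasi-invariant measure classes on $X_1$ and on $X_2$, and the corresponding non-singular actions are orbit equivalent.
\end{enumerate}
\end{Corint}

For minimal actions, the crossed products in (2) are among the fixed point algebras realized in \cite{Suz}.
So the conjugacy class of a single automorphism of $\mathcal{O}_2$ can record all the non-amenable measurable orbit structures of $\Gamma\curvearrowright X$.

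Theorem \ref{Thm:general} also has consequences for finite von Neumann algebras.
For an inclusion $Q\subset M$, the \emph{quasi-normalizer} $\QN_M(Q)$ consists of those $x\in M$ for which there are $x_1,\ldots,x_n\in M$ with $Qx\subset\sum_i x_iQ$ and $xQ\subset\sum_i Qx_i$.

\begin{Thmint}\label{Thm:QN}
Let a countable weakly amenable bi-exact group $\Gamma$ act on a tracial von Neumann algebra $B$, preserving the trace.
Put $M:=B\vnc\Gamma$.
Let $p\in M$ be a projection and let $Q\subset pMp$ be a von Neumann subalgebra which is amenable relative to $B$.
Then $Q\prec_M B$, or $\QN_{pMp}(Q)''$ is amenable relative to $B$.

In particular, the quasi-normalizer of a diffuse amenable subalgebra of $L(\Gamma)$ generates an amenable algebra.
\end{Thmint}

For the normalizer, this is the dichotomy of Popa--Vaes \cite{PV1}, \cite{PV2}, which extends the strong solidity theorems of Ozawa--Popa \cite{OP} and Chifan--Sinclair \cite{CS}.
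Stable normalizers were treated by Boutonnet--Houdayer--Vaes \cite{BHV}.
For free group factors, the last assertion of Theorem \ref{Thm:QN} was deduced by Hayes--Jekel--Kunnawalkam Elayavalli \cite{HJK} from the random matrix solution of the Peterson--Thom conjecture.
Our proof does not involve random matrices, and it allows crossed products and groups with property (T).

Our last application concerns Grothendieck's approximation properties for Banach spaces.

\begin{Thmint}\label{Thm:AP}
In the situation of Theorem \ref{Thm:bidual}, the dual of $B\rc\Gamma$ has the approximation property.
If $G$ is $\mathbb{Z}^2\rtimes\SL(2,\mathbb{Z})$ or $\mathbb{Z}_2\wr\mathbb{F}_n$ with $2\leq n\leq\infty$, then $\rg(G)$ and its dual have the approximation property, and both fail the bounded approximation property.
\end{Thmint}

These group algebras were known to fail the \emph{completely} bounded approximation property \cite{Haa}, \cite{Oz12}.
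Whether a dual space with the approximation property must have the metric one is a classical question going back to Grothendieck; see \cite{Cas}.
A counterexample can be extracted from the recent construction in \cite{OAI} (see Section 6 of \cite{God} for the link).
Theorem \ref{Thm:AP} is independent of that construction, and it provides a counterexample among the classical spaces of harmonic analysis: the reduced Fourier--Stieltjes algebra of $G$.

The proof of Theorem \ref{Thm:general} takes place in the standard form of $\pi(B\rc\Gamma)''$.
Weak amenability forces this bimodule to be weakly contained in the standard form of a von Neumann algebra crossed product.
For this step we adapt the method of Haagerup and Pisier (Chapters 22 and 23 of \cite{Pis}) and of Bannon--Marrakchi--Ozawa (the appendix of \cite{BMO}).
Disjointness then places the bimodule at infinity in $\Gamma$, where bi-exactness can be used as in Ozawa's proof of solidity \cite{Oz04}.

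\subsection*{Notations}
The following conventions are in force throughout.
\begin{itemize}
\item Representations are unital, and `u.c.p.' means unital completely positive.
\item We write $\odot$, $\otimes$, $\vnt$ for algebraic, minimal, and von Neumann algebra tensor products, and $\rc$, $\vnc$ for reduced and von Neumann algebra crossed products. The canonical unitaries are denoted by $\lambda_s$.
\item The standard form of a von Neumann algebra $M$ is denoted by $L^2(M)$, and its conjugation by $J$. For a normal state $\psi$, the vector of the positive cone which implements $\psi$ is $\xi_\psi$.
\item For a covariant representation $(\pi,u)$ of $\Gamma\curvearrowright B$ on $H$, let $\tilde\pi$ be the representation of $B\rc\Gamma$ on $\ell^2(\Gamma)\otimes H$ given by
\[\tilde\pi(b\lambda_s):=\lambda_s\otimes\pi(b)u_s.\]
By Fell's absorption principle, this is the regular representation induced by $\pi|_B$.
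\end{itemize}
Our general reference for operator algebras and approximation properties of groups is \cite{BO}.

\section{Proofs, applications, and remarks}

We begin with three lemmas on standard forms.
For a normal state $\psi$ on a von Neumann algebra $M$, elements $a,b\in M$, and $r>0$, put
\begin{align*}
[a,b]_\psi&:=\langle aJbJ\xi_\psi,\xi_\psi\rangle,\\
q_\psi(r,a)&:=\inf\{r\psi(x^\ast x)+r^{-1}\psi(yy^\ast):x,y\in M,\ x+y=a\}.
\end{align*}
The first lemma belongs to the theory of Pusz--Woronowicz \cite{PW}.
We prove it in the form that we need.

\begin{Lem}\label{Lem:PW}
Let $\psi$ be a normal state on $M$.
\begin{enumerate}
\item For every $a\in M$,
\[2\sup_{r>0}q_\psi(r,a)\leq[a,a]_\psi\leq\int_0^\infty q_\psi(r,a)\,\frac{dr}{r}.\]
\item Let $F$ be a positive semidefinite sesquilinear form on a $\sigma$-weakly dense $\ast$-subalgebra of $M$.
If $|F(a,b)|^2\leq\psi(a^\ast a)\psi(bb^\ast)$ for all $a,b$, then $F(a,a)\leq[a,a]_\psi$ for all $a$.
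\end{enumerate}
\end{Lem}
\begin{proof}
By strong-$\ast$ density, the form $F$ extends to $M$ with the same properties.
Let $p$ be the support of $\psi$ and write
\[a=pap+a(1-p)+(1-p)ap.\]
The second term is null for $\psi(x^\ast x)$ and the third is null for $\psi(yy^\ast)$.
Hence $F(a,a)$ and $q_\psi(r,a)$ depend only on $pap$, as does $[a,a]_\psi$.
Compressing $x$ and $y$ by $p$ shows that $q_\psi(r,pap)$ can be computed in $pMp$.
So we may assume that $\psi$ is faithful.
Let $\Delta$ be its modular operator.
Then $M\xi_\psi$ is a core for $\Delta^{1/2}$, and
\[\psi(yy^\ast)=\|\Delta^{1/2}y\xi_\psi\|^2,\qquad [a,a]_\psi=\langle\Delta^{1/2}a\xi_\psi,a\xi_\psi\rangle.\]

(1) By the spectral theorem, $q_\psi(r,a)=\langle f_r(\Delta)a\xi_\psi,a\xi_\psi\rangle$, where $f_r(t)=rt/(r^2+t)$.
It remains to note that $2f_r(t)\leq t^{1/2}\leq\int_0^\infty f_r(t)\,dr/r$.

(2) Equip the domain of $\Delta^{1/2}$ with the graph inner product.
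On this Hilbert space the forms $\psi(a^\ast a)$, $\psi(aa^\ast)$, $[a,a]_\psi$ are represented by $S:=(1+\Delta)^{-1}$, $T:=1-S$, $(ST)^{1/2}$ respectively, and $F$ is represented by a bounded positive operator $X$.
Put $S_\epsilon:=S+\epsilon$ and $T_\epsilon:=T+\epsilon$.
The assumption gives $\|T_\epsilon^{-1/2}XS_\epsilon^{-1/2}\|\leq1$.
This operator is similar to the positive operator $(S_\epsilon T_\epsilon)^{-1/4}X(S_\epsilon T_\epsilon)^{-1/4}$, which therefore has spectral radius at most $1$.
Thus $X\leq(S_\epsilon T_\epsilon)^{1/2}$. Now let $\epsilon\to0$.
\end{proof}

\begin{Lem}\label{Lem:dec}
Let $a_1,\ldots,a_n\in M$ satisfy $\|\sum_k a_kJa_kJ\|\leq1$, and let $r>0$.
Then there are decompositions $a_k=x_k+y_k$ in $M$ such that
\[r\sum_k x_k^\ast x_k+r^{-1}\sum_k y_ky_k^\ast\leq\frac12.\]
\end{Lem}
\begin{proof}
For $x=(x_k)_k\in M^n$, let $Z(x)$ be the left hand side, with $y_k:=a_k-x_k$.
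By Lemma \ref{Lem:PW} (1), $\inf_x\psi(Z(x))\leq1/2$ for every normal state $\psi$.
Let $\eta_1,\ldots,\eta_m\in L^2(M)$ be unit vectors and let $\epsilon>0$.
The functions $x\mapsto\langle Z(x)\eta_j,\eta_j\rangle$ are convex, and each convex combination of them has infimum at most $1/2$.
By the separation theorem in $\mathbb{R}^m$, there is an $x$ at which all of them are less than $1/2+\epsilon$.

We thus obtain a net $(x^{(i)})_i$, which we may take to be universal, such that
\[\limsup_i\langle Z(x^{(i)})\eta,\eta\rangle\leq\frac12\|\eta\|^2\qquad\text{for all }\eta\in L^2(M).\]
For each $\eta$, the net $x_k^{(i)}\eta$ is eventually bounded, so it converges weakly to a vector $x_k\eta$ of norm at most $(2r)^{-1/2}\|\eta\|$.
The resulting bounded operator $x_k$ commutes with $M'$, hence belongs to $M$.
The vectors $(a_k-x_k^{(i)})^\ast\eta$ converge weakly to $(a_k-x_k)^\ast\eta$.
Weak lower semicontinuity of the norm now gives $Z(x)\leq1/2$.
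\end{proof}

Let $\bar A$ denote the complex conjugate of a \Cs-algebra $A$.
A $\ast$-homomorphism $\rho\colon A\to M$ gives a $\ast$-representation $\sigma_\rho$ of $A\odot\bar A$ on $L^2(M)$, namely
\[\sigma_\rho(a\otimes\bar b):=\rho(a)J\rho(b)J.\]
The next lemma is a \Cs-algebraic variant of the results in \cite{Pis} and \cite{BMO} mentioned in the Introduction.

\begin{Lem}\label{Lem:wc}
Let $A$ be a unital \Cs-algebra.
Let $\rho\colon A\to M$ and $\pi\colon A\to R$ be unital $\ast$-homomorphisms into von Neumann algebras, with $\pi(A)''=R$.
Assume that there is a completely bounded map $E\colon M\to R$ with $E\circ\rho=\pi$.
Then
\[\|\sigma_\pi(t)\|\leq\|\sigma_\rho(t)\|\qquad\text{for all }t\in A\odot\bar A.\]
\end{Lem}
\begin{proof}
Put $C:=\|E\|_{\rm cb}$.
Fix a normal state $\psi$ on $R$ and set $\omega(t):=\langle\sigma_\pi(t)\xi_\psi,\xi_\psi\rangle$.
Let $\mathcal{P}$ be the set of finite sums $\sum_k a_k\otimes\bar a_k$.
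This is a convex cone which contains $1$ and is closed under products and adjoints, and $\omega$ is non-negative on it.
We first show that
\begin{equation}\label{eq:cone}
\omega(t)\leq\|\sigma_\rho(t)\|\qquad\text{for }t\in\mathcal{P}.
\end{equation}

Let $t=\sum_k a_k\otimes\bar a_k$ with $\|\sigma_\rho(t)\|\leq1$, and take $w\geq\max\{1,\sum_k\|a_k\|^2\}$.
For $r>0$, decompose $\rho(a_k)=x_k+y_k$ as in Lemma \ref{Lem:dec}.
Then $\pi(a_k)=E(x_k)+E(y_k)$.
Applying $E$ to the column $(x_k)_k$ and to the row $(y_k)_k$, we obtain
\[\sum_k q_\psi(r,\pi(a_k))\leq C^2.\]
The two trivial decompositions bound the same sum by $w\min\{r,r^{-1}\}$.
We use the first bound for $r\in[w^{-1},w]$ and the second one elsewhere.
Lemma \ref{Lem:PW} (1) then gives
\[\omega(t)\leq2+2C^2\log w.\]
This estimate also applies to $(t^\ast t)^m\in\mathcal{P}$, with $w^{2m}$ in place of $w$.
As $\omega$ is a vector state,
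\[\omega(t)^{2m}\leq\omega((t^\ast t)^m)\leq2+4mC^2\log w\qquad\text{for all }m\geq1.\]
Hence $\omega(t)\leq1$, and \eqref{eq:cone} follows by scaling.

By \eqref{eq:cone}, the convex set $\{\sigma_\rho(t):t\in\mathcal{P},\ \omega(t)=1\}$ misses the open unit ball of $\mathbb{B}(L^2(M))$.
So there is a functional $f$ on $\mathbb{B}(L^2(M))$ of norm at most $1$ whose real part is at least $1$ on this set.
Since the set contains $1$, the functional $f$ is a state.
Normalizing $t+\epsilon1$ and letting $\epsilon\to0$, we get
\[{\rm Re}\,f(\sigma_\rho(t))\geq\omega(t)\qquad\text{for all }t\in\mathcal{P}.\]
Note that $J\sigma_\rho(a\otimes\bar b)J=\sigma_\rho(b\otimes\bar a)$.
After averaging $f$ with the state $x\mapsto\overline{f(JxJ)}$, we may therefore assume that the form
\[F(a,b):=f(\sigma_\rho(a\otimes\bar b))\]
is Hermitian.
Then $F(a,b)-\omega(a\otimes\bar b)$ is a positive semidefinite form which vanishes at $(1,1)$.
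By the Cauchy--Schwarz inequality, $F(a,1)=\psi(\pi(a))$ and $F(1,b)=\overline{\psi(\pi(b))}$.
The Cauchy--Schwarz inequality for the state $f$ now yields
\[|F(a,b)|^2\leq\psi(\pi(a^\ast a))\,\psi(\pi(bb^\ast)).\]
In particular $F$ descends to $\pi(A)$, and Lemma \ref{Lem:PW} (2) gives $F(a,a)\leq\omega(a\otimes\bar a)$.
So equality holds, and $\omega=f\circ\sigma_\rho$ by polarization.

It follows that, for every $t\in A\odot\bar A$, the restriction of $\sigma_\pi(t)$ to the cyclic subspace generated by $\xi_\psi$ has norm at most $\|\sigma_\rho(t)\|$.
As $\psi$ varies, these reducing subspaces span $L^2(R)$.
This proves the lemma.
\end{proof}

We now recall the two assumptions on $\Gamma$; see Sections 12.3 and 15.1 of \cite{BO}.
The group is \emph{weakly amenable} if there are finitely supported functions $\varphi_i$ on $\Gamma$ which converge pointwise to $1$ and for which the Schur multipliers $[\varphi_i(st^{-1})]_{s,t}$ have norm at most some constant $C$.
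The maps
\[m_i(b\lambda_s):=\varphi_i(s)b\lambda_s\]
then have completely bounded norm at most $C$ on all reduced and von Neumann algebra crossed products by $\Gamma$.
The group is \emph{bi-exact} if it is exact and there is a map $\nu\colon\Gamma\to{\rm Prob}(\Gamma)$ with
\begin{equation}\label{eq:biexact}
\lim_{x\to\infty}\|\nu(sxt)-s\cdot\nu(x)\|_1=0\qquad\text{for all }s,t\in\Gamma.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm:general}]
Put $A:=B\rc\Gamma$, $R:=\pi(A)''$, $P:=\pi(B)''$, and $u_s:=\pi(\lambda_s)$.
The assumption and the conclusion depend only on the quasi-equivalence class of $\pi$.
So we may assume that $\pi$ acts on $L^2(R)$.
Let $\Gamma$ act on $P$ by ${\rm Ad}(u_s)$, put $M:=P\vnc\Gamma$, and let $\rho\colon A\to M$ be the canonical $\ast$-homomorphism.
Its image is $\sigma$-weakly dense.

For $x\in M$, denote by $x_s\in P$ the $s$-th Fourier coefficient of $x$.
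Define normal maps $E_i\colon M\to R$ by the finite sums
\[E_i(x):=\sum_{s\in\Gamma}\varphi_i(s)x_su_s.\]
Then $E_i\circ\rho=\pi\circ m_i$.
Hence $E_i$ has completely bounded norm at most $C$ on $\rho(A)$, and by Kaplansky's density theorem also on $M$.
A point-$\sigma$-weak cluster point $E$ of the $E_i$ is completely bounded and satisfies $E\circ\rho=\pi$.
By Lemma \ref{Lem:wc} and Arveson's extension theorem, there is a u.c.p.\ map
\[\Theta\colon\mathbb{B}(L^2(M))\to\mathbb{B}(L^2(R))\qquad\text{with}\qquad\Theta\circ\sigma_\rho=\sigma_\pi.\]
Both $\rho(A)$ and $J\rho(A)J$ lie in the multiplicative domain of $\Theta$.

We have $L^2(M)=\ell^2(\Gamma)\otimes L^2(P)$.
The algebra $\ell^\infty(\Gamma)\otimes1$ commutes with $P$ and with $JPJ$.
The unitaries $\lambda_s$ and $J\lambda_sJ$ normalize it, and implement the left and the right translations respectively.
Let $\Theta_0$ be the restriction of $\Theta$ to $\ell^\infty(\Gamma)$.
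Then the image of $\Theta_0$ commutes with $\pi(B)$ and with $J\pi(B)J$.
Moreover $\Theta_0$ carries left translations to ${\rm Ad}(u_s)$ and right translations to ${\rm Ad}(Ju_sJ)$.

We claim that $\Theta_0$ vanishes on $c_0(\Gamma)$.
Put $c_s:=\Theta_0(\delta_s)$.
These are positive operators in $\pi(B)'$ with $\sum_s c_s\leq1$ and $u_tc_su_t^\ast=c_{ts}$.
Hence
\[W\eta:=\sum_{s\in\Gamma}\delta_s\otimes c_s^{1/2}\eta\]
defines a contraction which intertwines $\pi$ and $\tilde\pi$.
By disjointness $W=0$, which proves the claim.

For $f\in\ell^\infty(\Gamma)$, define $\nu^\ast f\in\ell^\infty(\Gamma)$ by $(\nu^\ast f)(x):=\int f\,d\nu(x)$, and put $\Phi(f):=\Theta_0(\nu^\ast f)$.
By \eqref{eq:biexact}, modulo $c_0(\Gamma)$ the map $\nu^\ast$ is equivariant for left translations and each $\nu^\ast f$ is invariant under right translations.
Therefore the u.c.p.\ map $\Phi$ is equivariant and its image commutes with all $Ju_sJ$.
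The image also commutes with $J\pi(B)J$, so it lies in $(JRJ)'=R$.
Since it commutes with $\pi(B)$ as well, $\Phi$ is the required map.
\end{proof}

To make use of such a map, we need a standard consequence of exactness.

\begin{Lem}\label{Lem:ext}
Let an exact group $\Gamma$ act on a unital \Cs-algebra $B$, and let $(\pi,u)$ be a covariant representation on $H$.
Let $\Phi\colon\ell^\infty(\Gamma)\to\pi(B)'$ be an equivariant u.c.p.\ map.
Then
\[(f\otimes b)\lambda_s\mapsto\Phi(f)\pi(b)u_s\]
extends to a u.c.p.\ map $(\ell^\infty(\Gamma)\otimes B)\rc\Gamma\to\mathbb{B}(H)$.
Its domain is nuclear when $B$ is nuclear.
\end{Lem}
\begin{proof}
The maps $\Phi$ and $\pi$ have commuting images, so their product is an equivariant u.c.p.\ map on $\ell^\infty(\Gamma)\otimes B$.
By the covariant Stinespring dilation, it integrates to a u.c.p.\ map on the full crossed product.
Since $\Gamma$ is exact, its action on $\ell^\infty(\Gamma)$ is amenable.
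Hence the full and reduced crossed products coincide, and they are nuclear if $B$ is.
See Theorems 5.1.7 and 4.3.4 of \cite{BO}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:bidual}]
Put $A:=B\rc\Gamma$.
Let $R$ be the kernel in question, represented faithfully and normally on a Hilbert space $H$, and let $\pi\colon A\to R$ be the canonical map.
Every regular representation of $A$ extends normally to $B\sd\vnc\Gamma$, and is therefore disjoint from $\pi$.
Theorem \ref{Thm:general} and Lemma \ref{Lem:ext} provide a nuclear \Cs-algebra $D\supset A$ and a u.c.p.\ map $\Psi\colon D\to R$ extending $\pi$.

The product of $\Psi$ and $\id_{R'}$ is u.c.p.\ on $D\otimes_{\max}R'=D\otimes R'$.
Its restriction to $A\otimes R'$ is the representation $a\otimes y\mapsto\pi(a)y$.
Extend this representation to a u.c.p.\ map $A\otimes\mathbb{B}(H)\to\mathbb{B}(H)$.
As $A\otimes1$ lies in the multiplicative domain, the restriction to $1\otimes\mathbb{B}(H)$ is a conditional expectation onto $\pi(A)'=R'$.
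Thus $R'$ is injective, and hence so is $R$.
\end{proof}

\begin{Rem}
Let $\Gamma$ be an infinite ICC hyperbolic group, and realize $A=\rg(\Gamma)$ as a fixed point algebra in $\mathcal{O}_2$ by \cite{Suz}.
Then a representation $\pi$ of $A$ extends to a u.c.p.\ map $\mathcal{O}_2\to\pi(A)''$ if and only if it is disjoint from the regular representation.
Indeed, by the last paragraph of the above proof, such an extension exists exactly when $\pi(A)''$ is injective.
So the regular representation is the only obstruction to a weak expectation onto this fixed point algebra.
\end{Rem}

\begin{Rem}\label{Rem:sharp}
The group $\mathbb{Z}\times\mathbb{F}_2$ is weakly amenable, and $\mathbb{Z}^2\rtimes\SL(2,\mathbb{Z})$ is bi-exact \cite{Oz09}.
Each has a non-amenable quotient by an infinite amenable normal subgroup.
The regular representation of this quotient is tempered, is disjoint from the regular representation of the whole group, and generates a non-injective algebra.
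So both assumptions on $\Gamma$ are needed in Theorem \ref{Thm:bidual}.
\end{Rem}

\begin{proof}[Proof of Corollary \ref{Cor}]
An isomorphism of \Cs-algebras matches the non-injective factors which occur as direct summands of their second duals.
By Theorem \ref{Thm:bidual}, for a crossed product $B\rc\Gamma_i$ with $B$ unital and nuclear, these are the non-injective factor summands of $B\sd\vnc\Gamma_i$.

(1) Take an irreducible representation of $D_2$ on a Hilbert space $K$.
Then $L(\Gamma_2)\vnt\mathbb{B}(K)$ is a non-injective factor summand of $(\rg(\Gamma_2)\otimes D_2)\sd$.
Applying the above to the trivial action of $\Gamma_1$ on $D_1$, we obtain
\[L(\Gamma_2)\vnt\mathbb{B}(K)\cong L(\Gamma_1)\vnt P\]
for a factor summand $P$ of $D_1\sd$.
The factor $P$ has separable predual and must be semifinite.
If it were of type II, then passing to a finite corner would express $L(\Gamma_2)$ as a tensor product of two II$_1$ factors.
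This is impossible by \cite{Oz04}.
Hence $P$ is of type I.

(2) Consider a free action $\Gamma\curvearrowright X$ as in the statement.
For each $s\neq e$, there is a finite Borel partition of $X$ into sets $Y$ with $sY\cap Y=\emptyset$.
So the action on $C(X)\sd$ is free, and the center of $C(X)\sd\vnc\Gamma$ consists of the invariant elements of $C(X)\sd$.
Its minimal projections are the supports of the ergodic quasi-invariant probability measures $\mu$.
The corresponding summand is $L^\infty(X,\mu)\vnc\Gamma$, which is injective exactly when $\Gamma\curvearrowright(X,\mu)$ is amenable \cite{Zim}.
This gives the bijection, together with isomorphisms of the associated factors.
Houdayer--Vaes \cite{HV} proved that for a free ergodic non-amenable non-singular action of a hyperbolic group, $L^\infty(X,\mu)$ is the only Cartan subalgebra of the crossed product up to unitary conjugacy.
Hence the isomorphisms can be chosen to preserve the Cartan subalgebras, and the actions are orbit equivalent by \cite{FM}.
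\end{proof}

We next explain the terminology of Theorem \ref{Thm:QN}.
An $M$-$N$-bimodule $H$ is \emph{weakly contained} in another one $H'$ if the norm of each element of $M\odot N\op$ on $H$ is at most its norm on $H'$.
This relation is preserved by relative tensor products \cite{AD}.
A subalgebra $Q\subset pMp$ is \emph{amenable relative to $B$} if the $M$-$Q$-bimodule $L^2(Mp)$ is weakly contained in $L^2(M)\otimes_BL^2(Mp)$; see \cite{OP}, \cite{PV1}.
Popa's relation $Q\prec_MB$ \cite{Pop} fails if and only if there is a net of unitaries $a_i\in Q$ such that
\begin{equation}\label{eq:Popa}
\lim_i\|E_B(xa_iy)\|_2=0\qquad\text{for all }x,y\in M.
\end{equation}
Here and below, $E_B$ and $E_Q$ are the trace preserving conditional expectations.

The bimodule in the next proof is modelled on the one used by Popa--Vaes in \cite{PV1}.
The additional free unitary is what gives access to the quasi-normalizer.

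\begin{proof}[Proof of Theorem \ref{Thm:QN}]
Assume that $Q\not\prec_MB$.
Put $M_0:=pMp$, and form the tracial amalgamated free product
\[N:=M_0\ast_Q(Q\vnt L(\mathbb{Z})).\]
Let $v$ be the canonical generator of $L(\mathbb{Z})$.
Consider the $M$-$N$-bimodule
\[H:=L^2(Mp)\otimes_QL^2(N).\]
The vector $\xi:=p\otimes1$ is $Q$-central and generates $H$ as a bimodule.

Let $\Gamma$ act on $D:=B\otimes_{\max}N\op$ through the first factor.
The bimodule $H$ gives a covariant representation $\pi$ of $\Gamma\curvearrowright D$.
The unitary $\delta_s\otimes\lambda_s\eta\mapsto\lambda_s\otimes\eta$ identifies $\tilde\pi$ with the representation given by the bimodule $L^2(M)\otimes_BH$.
Tensoring the weak containment in the definition of relative amenability with $L^2(N)$ over $Q$, we see that $H$ is weakly contained in $L^2(M)\otimes_BH$.
Hence $\pi$ is a representation of $D\rc\Gamma$.

We check that $\pi$ and $\tilde\pi$ are disjoint.
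An intertwiner $W\colon H\to L^2(M)\otimes_BH$ is an $M$-$N$-bimodule map.
So $aW(\xi)a^\ast=W(\xi)$ for all unitaries $a\in Q$.
On the other hand, for $(a_i)_i$ as in \eqref{eq:Popa}, $x,y\in M$ and $\eta,\eta'\in H$, we have
\[|\langle a_i(x\otimes\eta)a_i^\ast,y\otimes\eta'\rangle|\leq\|\eta\|\,\|E_B(y^\ast a_ix)^\ast\eta'\|\longrightarrow0.\]
Thus $a_iW(\xi)a_i^\ast\to0$ weakly.
It follows that $W(\xi)=0$, and so $W=0$.

Theorem \ref{Thm:general} now gives an equivariant u.c.p.\ map $\Phi\colon\ell^\infty(\Gamma)\to\mathbb{B}(H)$.
Its image commutes with the left action of $B$.
It also commutes with the von Neumann algebra $\mathcal{T}$ generated by the right action of $N$ and by all bounded $M$-$N$-bimodule endomorphisms of $H$.

Let $e$ be the projection of $H$ onto $L^2(Mp)\otimes1\cong L^2(Mp)$.
It commutes with the left action of $M$.
Therefore $\Phi_0:=e\Phi(\,\cdot\,)e$ is an equivariant u.c.p.\ map into $\mathbb{B}(L^2(Mp))$ whose image commutes with $B$.
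Let $P$ be the von Neumann algebra of all $y\in M_0$ whose right action on $L^2(Mp)$ commutes with the image of $\Phi_0$.
We will show that $P$ contains the quasi-normalizer and is amenable relative to $B$.

Let $e_0$ be the projection of $H$ onto $L^2(Mp)\otimes_QL^2(M_0)$.
We first observe the following.
\begin{equation}\label{eq:compress}
\text{If $X\in\mathcal{T}$ commutes with $e_0$, then $eXe$ commutes with $\Phi_0(\ell^\infty(\Gamma))$.}
\end{equation}
Since $v$ commutes with $Q$, the map $\eta\otimes n\mapsto\eta\otimes vn$ is a bimodule endomorphism.
So the unitary $U\colon\eta\otimes n\mapsto\eta\otimes vnv^\ast$ belongs to $\mathcal{T}$, and so does the projection $e_1$ onto its fixed vectors.
Clearly $e\leq e_1$.
For $z,z'\in Mp$, for $y,y'\in M_0$ with $E_Q(y)=E_Q(y')=0$, and for $k\neq0$, freeness gives
\[\langle U^k(z\otimes y),z'\otimes y'\rangle=\tau\bigl(y'^\ast E_Q(z'^\ast z)v^kyv^{-k}\bigr)=0.\]
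By the mean ergodic theorem, $e_1(e_0-e)=0$.
Thus $e_1e_0=e=e_0e_1$.
For $X$ as in \eqref{eq:compress}, the operator $e_1Xe_1\in\mathcal{T}$ commutes with $e_0$ and $e_1$, hence with $e$.
It also commutes with the image of $\Phi$, and its compression by $e$ is $eXe$.
This proves \eqref{eq:compress}.

Now let $x\in\QN_{M_0}(Q)$, and let $K$ be the closed linear span of $QxQ$ in $L^2(M_0)$.
On either side, $K$ is a closed submodule of a finitely generated Hilbert $Q$-module, and so is finitely generated.
Choose a basis $\xi_1,\ldots,\xi_k$ of $K$ as a right module and a basis $\zeta_1,\ldots,\zeta_l$ as a left module.
This means that these vectors generate the respective modules, and that
\[E_Q(\xi_i^\ast\xi_j)=\delta_{ij}p_i,\qquad E_Q(\zeta_i\zeta_j^\ast)=\delta_{ij}p_i'\]
for projections $p_i,p'_i\in Q$.
For $a\in Q$ we have $a\xi_j=\sum_i\xi_i\theta_{ij}(a)$, where $\theta=[\theta_{ij}]\colon Q\to\mathbb{M}_k(Q)$ is a $\ast$-homomorphism.
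Consequently $\sum_i\xi_i\xi_i^\ast\in L^1(M_0)$ commutes with $Q$.
Similarly, so does $\sum_j\zeta_j^\ast\zeta_j$.
For $c>0$, let $q,q'\in Q'\cap M_0$ be the spectral projections of these two elements for the interval $[0,c]$.
The map
\[\iota\colon K\to L^2(M_0),\qquad\iota(\eta):=q\eta q',\]
is $Q$-bimodular, and the vectors $x_i:=\iota(\xi_i)$ and $\iota(\zeta_j)$ belong to $M_0$.

Define
\begin{align*}
\alpha&\colon L^2(Mp)\otimes_QK\to L^2(Mp),&\alpha(z\otimes\eta)&:=z\iota(\eta)\quad(z\in Mp),\\
\beta&\colon L^2(N)\to K\otimes_QL^2(N),&\beta(n)&:=\sum_i\xi_i\otimes x_i^\ast n.
\end{align*}
The left basis identifies the domain of $\alpha$ with $\bigoplus_jL^2(Mp)p_j'$, and then $\alpha$ is given by right multiplication by the bounded elements $\iota(\zeta_j)$.
So $\alpha$ is a bounded $M$-$Q$-bimodule map.
The map $\beta$ is bounded and right $N$-linear.
It is left $Q$-linear because $x_i^\ast a=\sum_j\theta_{ij}(a)x_j^\ast$ for $a\in Q$.
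Hence $(\alpha\otimes1)(1\otimes\beta)$ is a bounded bimodule endomorphism of $H$.
Composing it with the right action of $x\in N$, we obtain $X\in\mathcal{T}$ with
\[X(z\otimes n)=\sum_izx_i\otimes x_i^\ast nx.\]
As $x$ and the $x_i$ lie in $M_0$, this operator commutes with $e_0$.
Its compression $eXe$ is the right action of
\[y_c:=\sum_ix_iE_Q(x_i^\ast x)=q\,e_K(qxq')\,q',\]
where $e_K$ is the orthogonal projection of $L^2(M_0)$ onto $K$.
By \eqref{eq:compress}, $y_c\in P$.
As $c\to\infty$, we have $y_c\to e_K(x)=x$ in $L^2(M_0)$.
Therefore $x\in P$.

It remains to show that $P$ is amenable relative to $B$; the same then holds for its subalgebra $\QN_{M_0}(Q)''$.
For $t\in M\odot P\op$, write $\|t\|$ for its norm on $L^2(Mp)$, and $\|t\|_\sim$ for its norm on $L^2(M)\otimes_BL^2(Mp)\cong\ell^2(\Gamma)\otimes L^2(Mp)$.
Apply Lemma \ref{Lem:ext} to $\Phi_0$ and to the \Cs-algebra generated on $L^2(Mp)$ by the left action of $B$ and the right action of $P$.
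This gives $\|t\|\leq\|t\|_\sim$ whenever the first legs of $t$ have finite Fourier expansions.
For general $t$, the operator $(m_i\otimes\id)(t)$ on $\ell^2(\Gamma)\otimes L^2(Mp)$ is obtained from $t$ by the Schur multiplier of $\varphi_i$.
On $L^2(Mp)$, these operators converge weakly to $t$.
Hence
\[\|t\|\leq\sup_i\|(m_i\otimes\id)(t)\|_\sim\leq C\|t\|_\sim.\]
Applying this to the powers of $t^\ast t$ removes the constant $C$.
So $P$ is amenable relative to $B$.

The last assertion of the theorem is the case $B=\mathbb{C}$, since a diffuse algebra $Q$ satisfies $Q\not\prec_M\mathbb{C}$.
\end{proof}

We finally turn to Banach spaces.
A Banach space has the \emph{approximation property} if its identity map is a limit of finite rank operators, uniformly on compact sets.
It has the \emph{bounded approximation property} if these operators can be chosen uniformly bounded.
Both properties pass from the dual to the space itself; see \cite{Cas}.
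The negative part of Theorem \ref{Thm:AP} rests on the same spectral gap as the results of \cite{Haa} and \cite{Oz12}.
Random signs and translations take the place of complete boundedness.

\begin{proof}[Proof of Theorem \ref{Thm:AP}]
By Theorem \ref{Thm:bidual}, the dual of $B\rc\Gamma$ is $M_\ast\oplus R_\ast$, where $M=B\sd\vnc\Gamma$ and $R$ is injective.
Injective von Neumann algebras are semidiscrete, so their preduals have the metric approximation property.
This applies to $R_\ast$ and to $B^\ast$.
The preadjoints of the maps $m_i$ on $M$ are uniformly bounded.
They converge to the identity on the normal functionals which depend on a single Fourier coefficient, and these span a dense subspace of $M_\ast$.
So they converge to the identity uniformly on compact sets.
Each of them factors through a finite direct sum of copies of $B^\ast$, and is thus a limit of finite rank operators in the same topology.
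Hence $M_\ast\oplus R_\ast$ has the approximation property.

Now write the given group as $G=V\rtimes\Gamma$, with $V$ abelian and $\Gamma=\SL(2,\mathbb{Z})$ or $\mathbb{F}_n$.
Let $\Omega$ be the Pontryagin dual of $V$, with its Haar probability measure.
Then $A:=\rg(G)=C(\Omega)\rc\Gamma$.
By the first part, $A^\ast$ and $A$ have the approximation property.
It suffices to show that $A$ fails the bounded approximation property.
Suppose that it holds with bound $C$, and fix $\epsilon>0$.

Let $\kappa$ be the Koopman representation of $\Gamma$ on $L^2(\Omega)=\ell^2(V)$, and let $\kappa_0$ be its restriction to the orthogonal complement of the constants.
The non-zero elements of $V$ have amenable stabilizers, so $\kappa_0$ is weakly contained in the regular representation.
As $\Gamma$ is not amenable, there is a symmetric probability measure $\mu$ on $\Gamma$, with finite support $S$, such that $\|\kappa_0(\mu)\|\leq\epsilon$.
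The action on $\Omega$ is essentially free, because the fixed point set of $s\neq e$ is the annihilator of the infinite group $(s-1)V$.
So we can choose an open neighborhood $U$ of $1\in\Omega$, of measure at most $\epsilon$, with the following property:
for all $\omega$ outside a set of measure at most $|S|^{-1}$, the sets $s^{-1}(\omega U)$, $s\in S$, are pairwise disjoint.

Let $T\colon A\to A$ be a finite rank operator with $\|T\|\leq C$.
The function $\varphi(g):=\tau(T(\lambda_g)\lambda_g^\ast)$ belongs to $\ell^2(G)$.
For $s\in S$, define $h_s,k_s\in L^2(\Omega)$ by
\[h_s(\omega):=\sum_{v\in V}\varphi(vs)\overline{\omega(v)},\qquad k_s(\omega):=\sum_{v\in V}\varphi(sv)\overline{\omega(v)}=h_s(s\omega).\]
Put $h:=(\sum_s\mu(s)|h_s|^2)^{1/2}$ and $k:=(\sum_s\mu(s)|k_s|^2)^{1/2}$.
Let $E\colon A\to C(\Omega)$ be the canonical conditional expectation.
For $F\in C(\Omega)$ write $F^\omega:=F(\omega^{-1}\,\cdot\,)$.
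Then
\begin{equation}\label{eq:kernel}
\int_\Omega E\bigl(T(F^\omega\lambda_s)\lambda_s^\ast\bigr)(\omega)\,d\omega=\int_\Omega Fh_s,
\end{equation}
as one checks when $F$ is a character.
We claim that
\begin{equation}\label{eq:rowcol}
\int_Uh\leq2C,\qquad\int_Uk\leq2C.
\end{equation}

Take $F_s\in C_c(U)$, $s\in S$, with $\sum_s|F_s|^2\leq1$.
For signs $\varepsilon_s=\pm1$ and $\omega\in\Omega$, put $x:=\sum_s\varepsilon_sF_s^\omega\lambda_s$.
If the sets $s^{-1}(\omega U)$ are disjoint, then $xx^\ast=\sum_s|F_s^\omega|^2\leq1$.
In any case $\|x\|\leq|S|$.
So the mean of $\|x\|$ over $\omega$ is at most $2$.
Since $\sum_s|E(y\lambda_s^\ast)|^2\leq\|y\|^2$ for $y\in A$, we have
\[\Bigl|\sum_s\varepsilon_s\mu(s)^{1/2}E\bigl(T(x)\lambda_s^\ast\bigr)(\omega)\Bigr|\leq C\|x\|.\]
Averaging over the signs and over $\omega$, and using \eqref{eq:kernel}, we get $|\sum_s\mu(s)^{1/2}\int F_sh_s|\leq2C$.
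The supremum over all choices of $(F_s)_s$ gives the first inequality in \eqref{eq:rowcol}.
Replacing $T$ by $y\mapsto T(y^\ast)^\ast$ replaces $h_s$ by $\overline{k_{s^{-1}}}$, and so gives the second one.

Put $U_0:=U\cap\bigcap_{s\in S}sU$, and take $F\in C_c(U_0)$ with $0\leq F\leq1$ and $F(1)=1$.
The set $\{F^\omega\lambda_s:\omega\in\Omega,\ s\in S\}$ is compact.
So we can choose $T$ to move each of its elements by at most $1/2$.
By \eqref{eq:kernel}, $\int_{U_0}|h_s|\geq1/2$ for all $s\in S$.
Set $a:=(1_Uh)^{1/2}$ and $b:=(1_Uk)^{1/2}$.
At the points $\omega\in U_0$ where $h_s(\omega)\neq0$, we have
\[|h_s(\omega)|=\left(\frac{|h_s(\omega)|^2}{h(\omega)}\right)^{1/4}\left(\frac{|k_s(s^{-1}\omega)|^2}{k(s^{-1}\omega)}\right)^{1/4}\bigl(a(\omega)b(s^{-1}\omega)\bigr)^{1/2}.\]
We integrate over $U_0$ and against $\mu$.
H\"older's inequality and \eqref{eq:rowcol} give
\[\frac12\leq(2C)^{1/2}\langle\kappa(\mu)b,a\rangle^{1/2}.\]
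Since $a$ and $b$ are supported in a set of measure at most $\epsilon$,
\[\langle\kappa(\mu)b,a\rangle\leq\int a\int b+\epsilon\|a\|_2\|b\|_2\leq2\epsilon\|a\|_2\|b\|_2\leq4C\epsilon.\]
Thus $1\leq32C^2\epsilon$, which is false for small $\epsilon$.
\end{proof}

\begin{Rem}
In \cite{Suz}, every countably infinite group is shown to act outerly on every Kirchberg algebra with a fixed point algebra that lacks the completely bounded approximation property.
The fixed point algebras constructed there contain a complemented copy of $\rg(\mathbb{Z}_2\wr\mathbb{F}_\infty)$.
By Theorem \ref{Thm:AP}, they lack even the bounded approximation property.
In particular, they have no Schauder basis.
\end{Rem}

\end{document}
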